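# The Whittaker newform of GL(n) on the whole group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miyauchi and Matringe computed the Whittaker newform of a generic representation of $p$-adic $\mathrm{GL}_n$ on the diagonal torus. We compute it on the whole group, for every $n$ and every irreducible generic representation. On monomial matrices it is given by a power of the root number and one of Koike's universal characters. In general it is a Plancherel integral of Rankin–Selberg $\gamma$-factors against a determinant of Jacobi–Trudi type. As an application, cuspidal newforms on $\mathrm{GL}_n$ of level $\mathcal N$ have sup-norm $\gg \mathcal N^{\frac12\lfloor (n-1)^2/4\rfloor-\epsilon}$.

## 1. Introduction

Let $F$ be a non-archimedean local field of characteristic zero, with integers $\mathfrak o$, uniformizer $\varpi$, valuation $v$ and residue cardinality $q$. Let $\psi$ be an additive character of conductor $\mathfrak o$. Put $G_n=\mathrm{GL}_n(F)$ and $K_n=\mathrm{GL}_n(\mathfrak o)$. Let $B_n\supset U_n$ be the upper triangular and upper unipotent subgroups, and let $P_n$ be the subgroup with last row $(0,\dots,0,1)$. Let $K_1(m)\subset K_n$ be the subgroup with last row congruent to $(0,\dots,0,1)$ modulo $\varpi^m$. We write $\delta_n(t)=\prod|t_i|^{n+1-2i}$ and $\varpi^\lambda=\mathrm{diag}(\varpi^{\lambda_i})$, and $\mathbf e_i$ for the standard column vectors. *Dominant* means non-increasing.

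Let $\pi$ be an irreducible generic representation of $G_n$, with contragredient $\tilde\pi$, central character $\omega_\pi$ and conductor $c=c(\pi)$. Its newform $W_\pi\in\mathcal W(\pi,\psi)$ is the $K_1(c)$-fixed Whittaker function with $W_\pi(1)=1$. With $z=q^{-s}$, write
$$L_\pi(z)=L(s,\pi)=\prod_{i=1}^n(1-\alpha_iz)^{-1},\qquad L_{\tilde\pi}(z)=\prod_{i=1}^n(1-\tilde\alpha_iz)^{-1},\qquad \gamma_\pi(z)=\gamma(s,\pi,\psi).$$
Some of the $\alpha_i$ and $\tilde\alpha_i$ may be zero.

### 1.1 Previous results

Extending Shintani's formula [Sh], Miyauchi [Mi, Theorem 4.1] and, independently, Matringe [Ma] proved that for $\lambda\in\mathbf Z^{n-1}$
$$W_\pi(\varpi^{(\lambda,0)})=\delta_n^{1/2}(\varpi^{(\lambda,0)})\,s_\lambda(\alpha)\tag{1.1}$$
if $\lambda$ is a partition, and that the value is $0$ otherwise. This determines $W_\pi$ on one of the $\binom{c+n-1}{n-1}$ double cosets in $B_n\backslash G_n/K_1(c)$. The standard Atkin–Lehner relation between $W_\pi$ and $W_{\tilde\pi}$ gives one more.

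To my knowledge, the other cosets have been treated only in special cases.

* For $n=2$, Templier [Te] and Saha [Sa] obtained the values from $\mathrm{GL}_1$-twisted functional equations (Saha's "basic identity"). Assing [As] evaluated the resulting sums.
* For depth-zero and minimax cuspidal $\pi$, Girsch and Kurinczuk [GK] express $W_\pi$ as an average of the Paškūnas–Stevens Whittaker function. Groutides [Gr] inverts this relation.
* For Iwahori-spherical $\pi$, there are formulas for parahoric-fixed Whittaker functions on all Bruhat cells; see Karameris [Ka] and the references there. These include $W_\pi$ only when $c\le1$.

### 1.2 A closed formula on monomial matrices

Let $a+r=n-1$ with $a,r\ge 0$. For $A\in G_a$, $h\in G_r$ and a column vector $x\in F^r$, put
$$M(A,h,x)=\begin{pmatrix}A&0&0\\0&0&1\\0&h&hx\end{pmatrix}\in G_n .$$
For partitions $\lambda,\mu$, Koike's universal character [Ko] is
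$$s_{[\lambda;\mu]}(\alpha;\tilde\alpha)=\sum_\zeta(-1)^{|\zeta|}s_{\lambda/\zeta}(\alpha)\,s_{\mu/\zeta'}(\tilde\alpha),$$
where $\zeta'$ is the transpose of the partition $\zeta$.

**Theorem A.** *Let $\lambda\in\mathbf Z^a$, $\mu\in\mathbf Z^r$, $A=\varpi^\lambda$ and $h=\mathrm{diag}(\varpi^{c-\mu_r},\dots,\varpi^{c-\mu_1})$. If $\lambda$ and $\mu$ are partitions, then*
$$W_\pi(M(A,h,0))=\varepsilon(1,\pi,\psi)^r\;\delta_n^{1/2}(\mathrm{diag}(A,1,h))\;s_{[\lambda;\mu]}(\alpha;\tilde\alpha).$$
*Otherwise the value is $0$.*

Every monomial matrix has this form modulo the centre and $K_1(c)$. The case $r=0$ is (1.1), and $a=0$ is the Atkin–Lehner case. The new cases are $0<r<n-1$.

### 1.3 A formula on the whole group

**Representatives.** Let $I=\{i_0<\dots<i_k=n\}\subset\{1,\dots,n\}$ with $k\ge0$, and let $\mathbf m=(m_1\ge\dots\ge m_k\ge0)$. Let $\xi(I,\mathbf m)$ be the matrix whose first $n-1$ columns are the $\mathbf e_i$ with $i\ne i_0$, in order, and whose last column is $\mathbf e_{i_0}+\sum_{j\ge1}\varpi^{-m_j}\mathbf e_{i_j}$.

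For $t=\mathrm{diag}(t_1,\dots,t_n)$, put
$$y_0=t_{i_0},\quad r_0=n,\qquad y_j=\varpi^{-m_j}t_{i_j},\quad r_j=n-i_{j-1}\quad(1\le j\le k).$$
Let $j(i)$ be the least $j$ with $i\le i_j$, and put
$$\kappa_i=v(t_i/y_{j(i)})\ \ (i\notin I),\qquad \kappa_{i_j}=m_{j+1}\ \ (j<k),\qquad\kappa_n=0 .$$

**Spectral sets.** Let $X_r(m,\sigma)$ be the set of $\tau=\rho\otimes|\det|^\sigma$ with $\rho$ an irreducible tempered representation of $G_r$ and $c(\rho)\le m$. It is a finite union of quotients of compact tori. It carries the Plancherel measure $d\tau=d\rho$, normalized in §2.

Call $\sigma\in\mathbf R$ *admissible for $\pi$* if the following hold for all $r<n$, all $m$ and all $\tau\in X_r(m,\sigma)$:

1. $L(s,\tilde\pi\times\tau)$ has no pole with $\mathrm{Re}\,s\ge0$.
2. $L_\pi$ and $\gamma_\tau$ have no common pole in $\mathbf C$.

The $L$-factors of tempered pairs of bounded rank have their poles on finitely many vertical lines in $\mathrm{Re}\,s\le0$. Hence every large $\sigma$ is admissible. The exponents of a unitary generic representation lie in $(-\frac12,\frac12)$. Hence $b+\frac12$ is admissible if $\pi\otimes|\det|^{-b}$ is unitary.

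**Two operators.** Let $\tau\in X_r(m,\sigma)$, and let $u(z)$ be a rational function that is regular at $0$ and at the poles of $\gamma_\tau$ in $\mathbf C^\times$. Put
$$\ell_{\tau,e}(u)=\sum_p\operatorname{Res}_{z=p}\frac{u(z)\gamma_\tau(z)}{z^{e+1}},\qquad H_{\tau,m}u=L_\tau\cdot\big(u/L_\tau \bmod Q\big).$$
Here $p$ runs over $0$ and those poles, and "mod $Q$" denotes the remainder modulo the monic polynomial
$$Q(z)=z^{m+r-c(\tau)}/L_{\tilde\tau}(q^{-1}z^{-1}).$$
The nonzero roots of $Q$ are exactly the poles of $\gamma_\tau$ in $\mathbf C^\times$.

**Theorem B.** *Let $\sigma$ be admissible for $\pi$. For unitary $\pi$ one may take $\sigma=\frac12$.*

1. *$G_n$ is the union of the sets $U_n\,t\,\xi(I,\mathbf m)K_1(c)$ with $t$ diagonal and either $k=0$ or $c>m_1>\dots>m_k\ge0$.*
2. *For any $t,I,\mathbf m$, we have $W_\pi(t\xi(I,\mathbf m))=0$ unless $\kappa_i\ge\kappa_{i+1}$ for all $i\notin I$. If these inequalities hold, then*
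$$\begin{aligned}W_\pi(t\xi(I,\mathbf m))={}&\omega_\pi(y_0)\,\delta_n^{1/2}(t)\,q^{-\sum_{j=1}^k m_j(i_j-i_{j-1})}\\&\times\int\!\cdots\!\int D\,\prod_{j=1}^k\omega_{\tau_j}\!\Big((-1)^{r_{j-1}-1}\frac{y_j}{y_{j-1}}\Big)\gamma(1,\tau_{j-1}\times\tilde\tau_j,\psi)\;d\tau_k\cdots d\tau_1 .\end{aligned}$$
*Here $\tau_0=\pi$, each $\tau_j$ with $j\ge1$ runs over $X_{r_j}(m_j,\sigma+\frac{j-1}2)$, and*
$$D=\det\Big(\mathcal L_i\big(z^{n-1-l}L_\pi(z)\big)\Big)_{1\le i,l\le n-1},$$
$$\mathcal L_i=\ell_{\tau_{j+1},\,\kappa_i+n-1-i}\circ H_{\tau_j,m_j}\circ\dots\circ H_{\tau_1,m_1}\qquad (j=j(i)).$$
*By convention, $\ell_{\tau_{k+1},e}$ takes the Taylor coefficient of $z^e$.*

For $k=0$ there is no integral, $D$ is the Jacobi–Trudi determinant, and we recover (1.1). Data beyond the $L$- and $\varepsilon$-factors of $\pi$ must enter in general, because $W_\pi$ determines $\pi$.

**Example.** Let $\pi$ be supercuspidal, $I=\{n-1,n\}$ and $m_1=m\ge2$. Then $D=\varepsilon(0,\tau_1,\psi)^{n-1}$ if $\kappa_1=\dots=\kappa_{n-1}=c(\tau_1)$, and $D=0$ otherwise. So $W_\pi(M(\varpi^\lambda,h,\varpi^{-m}))$ vanishes unless $\lambda=(m,\dots,m)$, in which case it equals
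$$\frac{q^{-m}}{1-q^{-1}}\,\delta_n^{1/2}(\mathrm{diag}(\varpi^\lambda,1,h))\sum_\chi\chi\big((-1)^{n-1}h\big)\,\varepsilon(0,\chi,\psi)^{n-1}\varepsilon(1,\pi\otimes\chi^{-1},\psi).$$
The sum is over characters of $F^\times$ with $\chi(\varpi)=1$, $c(\chi)=m$ and $c(\pi\otimes\chi^{-1})=v(h)+(n-2)m$. For $n=2$ this is the supercuspidal case of Saha's identity.

### 1.4 Large values

Put $\vartheta_n=\frac12\lfloor(n-1)^2/4\rfloor$.

**Corollary C.**

1. *If $\pi$ is unitary, then $\sup|W_\pi|\ge q^{c\vartheta_n}$. If $\pi$ is tempered and $c=1$, then also $\sup|W_\pi|\ll_nq^{\vartheta_n}$.*
2. *Let $\Pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbf A_{\mathbf Q})$ of conductor $\mathcal N$. Let $\phi=\otimes\phi_v\in\Pi$ be a newvector at every prime. For the invariant probability measure modulo the centre,*
$$\|\phi\|_\infty\gg\mathcal N^{\vartheta_n-\epsilon}\|\phi\|_2 .$$
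*The implied constant depends only on $n$, $\epsilon$ and $(\Pi_\infty,\phi_\infty)$.*

For $n=2$, the large values in [Te, Sa] require a highly ramified central character. For $n\ge3$, Corollary C gives power growth for every newform. For $n\ge6$ the bound exceeds $\mathcal N^{(n-1)/2+o(1)}$, the square root of the index of $\Gamma_0(\mathcal N)$. This is a level-aspect analogue of the theorem of Brumley and Templier [BT].

**Method.** As in [Te, Sa], we use a functional equation to move a Weyl element. The main new step is Lemma 4.1, which uses a second functional equation to identify the resulting spectral components as explicit oldforms on a smaller group. This gives a closed recursion. Unipotently shifted integrals like those in the case $a=0$ of that lemma appear in [BKL] and in Nelson's problem in [FP], whose solution uses the Godement–Jacquet functional equation.

## 2. Tools

Haar measures give volume $1$ to $\mathfrak o$, $K_r$ and $U_r\cap K_r$. Integrals in $h$ are over $U_r\backslash G_r$. The unit circle is $\mathbf T$.

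**Conductors** [JPSS1, Ma]. A generic $\tau$ has no nonzero $K_1(m)$-fixed vector for $m<c(\tau)$, and
$$\gamma_\tau(z)=\varepsilon(1,\tau,\psi)\,(qz)^{c(\tau)}\,L_{\tilde\tau}(q^{-1}z^{-1})/L_\tau(z).\tag{2.1}$$

**Functional equations** [JPSS2, Theorem 2.7]. Let $\tau'$ be a generic representation of $G_r$, and let $W\in\mathcal W(\pi,\psi)$ and $V'\in\mathcal W(\tau',\psi^{-1})$. Put $\gamma^*=\omega_{\tau'}(-1)^{n-1}\gamma(s,\pi\times\tau',\psi)$. We state the equations after the substitution $h\mapsto w_r{}^th^{-1}$ on the dual side, where $w_r$ is the antidiagonal permutation matrix.

If $r=n-1-a$ with $a\ge0$, then
$$\begin{aligned}&\int W\begin{pmatrix}0&1_{a+1}\\h&0\end{pmatrix}V'(h)|\det h|^{s+\frac{a-1}2}dh\\&\qquad=\gamma^*\iint_{X\in M_{a\times r}(F)} W\begin{pmatrix}h&0&0\\X&1_a&0\\0&0&1\end{pmatrix}V'(h)|\det h|^{s-\frac{a+1}2}dX\,dh.\end{aligned}\tag{2.2}$$
If $r=n$, $\Phi$ is a Schwartz function on row vectors and $\hat\Phi(x)=\int\Phi(\eta)\psi(\eta x)\,d\eta$, then
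$$\int W(h)V'(h)\hat\Phi(h^{-1}\mathbf e_1)|\det h|^{s-1}dh=\gamma^*\int W(h)V'(h)\Phi({}^t\mathbf e_rh)|\det h|^sdh.\tag{2.3}$$
The left sides converge for $\mathrm{Re}\,s\ll0$ and lie in $L(1-s,\tilde\pi\times\tilde\tau')\,\mathbf C[q^{\pm s}]$. The integrals on the right converge for $\mathrm{Re}\,s\gg0$. The identities hold between rational functions of $q^{-s}$.

We also use multiplicativity of $\gamma$-factors [JPSS2, Theorem 3.1] and the relation $\gamma(s,\tau,\psi)\gamma(1-s,\tilde\tau,\psi)=\omega_\tau(-1)$.

**Kirillov models** [BZ, Be]. Let $\rho$ be an irreducible tempered representation of $G_r$. For $\eta\neq0$, restriction of $\mathcal W(\rho,\psi)$ to $\{h:{}^t\mathbf e_rh=\eta\}$ is injective. Its image contains all smooth $(U_r,\psi)$-equivariant functions with compact support modulo $U_r$. Applying $h\mapsto w_r{}^th^{-1}$ gives the same statements for the sets $\{h:hx=\mathbf e_1\}$ with $x\neq 0$.

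With $Z_r=(1-q^{-r})^{-1}$, the inner product
$$\langle V_1,V_2\rangle=Z_r\int_{U_{r-1}\backslash G_{r-1}}(V_1\overline{V_2})(\mathrm{diag}(g,1))\,dg\tag{2.4}$$
is $G_r$-invariant. We also have the integration formulas
$$\int\Theta(h)|\det h|\,dh=Z_r\iint\Theta(\mathrm{diag}(g,1)h_\eta)\,dg\,d\eta,\qquad {}^t\mathbf e_rh_\eta=\eta,\tag{2.5}$$
$$\int\Theta(h)|\det h|^{-1}dh=Z_r\iint\Theta(\mathrm{diag}(1,g)h^x)\,dg\,dx,\qquad h^xx=\mathbf e_1.\tag{2.6}$$
The constants are checked on the characteristic function of $U_rK_r$.

**Whittaker–Plancherel inversion** ([De]; in this form, [BP, §§2.13–2.14]). For $f\in C_c^\infty(U_r\backslash G_r,\psi)$, define its *$\rho$-component* $f_\rho\in\mathcal W(\rho,\psi)$ by $\langle f_\rho,V\rangle=\int f\overline V\,dh$ for all $V$. Then
$$f(h)=\int f_\rho(h)\,d\rho,\tag{2.7}$$
an absolutely convergent integral over the tempered dual. Here $d\rho$ is the Plancherel measure, whose density is given by the adjoint $\gamma$-factor. With our normalizations, its restriction to unramified $\rho$ is $L(1,\rho\times\tilde\rho)$ times the Sato–Tate probability measure.

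We also use the standard estimate $|V(\varpi^\nu k)|\ll\delta_r^{1/2}(\varpi^\nu)(1+\|\nu\|)^C$ for $V\in\mathcal W(\rho,\psi)$ and $k\in K_r$.

**Symbols.** Call a function $f$ on $G_r$ *spherical* if $f(ugk)=\psi(u)f(g)$ for $u\in U_r$ and $k\in K_r$. It is determined by the coefficients $c_\kappa=\delta_r^{-1/2}(\varpi^\kappa)f(\varpi^\kappa)$, which vanish unless $\kappa$ is dominant. Its *symbol* is the antisymmetric formal series
$$\mathsf S(f)=\Delta(z)\sum_\kappa c_\kappa s_\kappa(z),\qquad\Delta(z)=\prod_{i<j}(z_i-z_j).$$
For dominant $\kappa$, the coefficient of $\prod z_i^{\kappa_i+r-i}$ in $\mathsf S(f)$ is $c_\kappa$.

For $z\in\mathbf T^r$, let $\pi_z$ be the unramified representation with Satake parameter $z$. Let $W_z$ and $W'_z$ be its normalized spherical Whittaker functions for $\psi$ and $\psi^{-1}$. By [Sh], their coefficients are $s_\kappa(z)$. Therefore
$$\int fW_z'|\det|^sdh=(\mathsf S(f)/\Delta)(q^{-s}z),\qquad f=\int_{\mathbf T^r}(\mathsf S(f)/\Delta)(z^{-1})\,W_z\,d_{\mathrm{ST}}z.\tag{2.8}$$
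The first identity holds wherever the integral converges. The second holds when the symbol is the Fourier series of a smooth function on $\mathbf T^r$. Here $d_{\mathrm{ST}}z$ is the Sato–Tate measure, for which the $s_\kappa$ are orthonormal.

For tempered $\rho$, put $\Gamma_\rho(q^{-s})=\gamma(s+\frac12,\rho,\psi)$. This function has modulus $1$ on $\mathbf T$ and has no pole in $q^{-1/2}<|z|<\infty$. So its Laurent expansions on $\mathbf T$ and at $\infty$ agree.

**Lemma 2.1.** *Let $\rho$ be a tempered representation of $G_r$.*

*(a) Let $V\in\mathcal W(\rho,\psi)$ be $P_r(\mathfrak o)$-invariant. Define spherical functions on $G_{r-1}$ by $V_+(g)=V(\mathrm{diag}(g,1))$ and $V_-(g)=V\begin{pmatrix}0&1\\g&0\end{pmatrix}$. Then*
$$\mathsf S(V_-)=\mathsf S(V_+)\prod_i\Gamma_\rho(z_i)$$
*as rational functions of $w$ on each line $z=wz^\circ$ with $z^\circ\in\mathbf T^{r-1}$. The series $\mathsf S(V_+)$ converges for small $w$, and $\mathsf S(V_-)$ for large $w$.*

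*(b) For all $h\in G_r$, we have $\langle V_1,V_2\rangle=Z_r\int(V_1\overline{V_2})(\mathrm{diag}(1,g)h)\,dg$.*

*Proof.* Both parts are trivial for $r=1$. Part (a) is (2.2) for $\rho\times\pi_{z^\circ}$.

The right side of (b) is the invariant form (2.4) of $\tilde\rho$, transported by $h\mapsto w_r{}^th^{-1}$. It is therefore a constant multiple of the left side. To find the constant, take the $P_r(\mathfrak o)$-invariant $V$ with $\mathsf S(V_+)=\Delta$. By (a), $\mathsf S(V_-)/\Delta$ has modulus $1$ on $\mathbf T^{r-1}$. So $V_+$ and $V_-$ both have $L^2$-norm $1$, and the constant is $1$. ∎

**Lemma 2.2.** *In the notation of §1.3, the expansion of $\gamma_\tau\cdot H_{\tau,m}u$ at $\infty$ is $\sum_{e\le m+r-1}\ell_{\tau,e}(u)z^e$.*

*Proof.* Write $u/L_\tau=QS+R$, where $R$ is a polynomial with $\deg R<\deg Q$ and $S$ is regular at $0$ and at the roots of $Q$. By (2.1), $\gamma_\tau=Cz^{m+r}/(L_\tau Q)$ for a constant $C$. Hence
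$$u\gamma_\tau=Cz^{m+r}S+Cz^{m+r}R/Q .$$
For $e\le m+r-1$, the first term contributes nothing to $\ell_{\tau,e}(u)$. The second term is $\gamma_\tau H_{\tau,m}u$. It is $O(z^{m+r-1})$ at $\infty$, and all its finite poles are among the points $p$. The residue theorem finishes the proof. ∎

## 3. The basic identity and Theorem A

From now on $N=n-1=a+r$ with $r\ge1$, and $A=\varpi^\lambda$ with $\lambda\in\mathbf Z^a$. For a spherical function $f$ on $G_N$ and $x\in F^r$, define
$$R_xf(h)=\begin{cases}f(h)\,\psi({}^t\mathbf e_rhx),&a=0,\\[4pt]\displaystyle|\det h|^{-a/2}\int_{M_{a\times r}(F)}f\begin{pmatrix}h&0\\X&A\end{pmatrix}\psi({}^t\mathbf e_aXx)\,dX,&a\ge1.\end{cases}$$

Up to sign, the entries of $(\det A)A^{-1}X$ are $a\times a$ minors of $(X\ A)$. So if $f$ has compact support modulo $U_N$, then $X$ stays bounded and $R_xf\in C_c^\infty(U_r\backslash G_r,\psi)$. Also $R_xf(hk)=R_{kx}f(h)$ for $k\in K_r$.

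Let $W\in\mathcal W(\pi,\psi)$ be $P_n(\mathfrak o)$-invariant. Then
$$f_W(g)=|\det g|^{-1/2}W(\mathrm{diag}(g,1))$$
is spherical on $G_N$. Its coefficients are $(\delta_n^{-1/2}W)(\varpi^{(\kappa,0)})$, and they vanish unless $\kappa$ is a partition. Write $\mathsf S(W)=\mathsf S(f_W)$. By (1.1) and Cauchy's identity,
$$\mathsf S(W_\pi)=\det\big(z_i^{N-l}L_\pi(z_i)\big)_{i,l}.\tag{3.1}$$

Put $p=\begin{pmatrix}0&1_r&x\\A&0&0\\0&0&1\end{pmatrix}$. Then
$$\begin{pmatrix}0&1_{a+1}\\h&0\end{pmatrix}p=M(A,h,x),\qquad\begin{pmatrix}h&0&0\\X&1_a&0\\0&0&1\end{pmatrix}p=\begin{pmatrix}0&h&hx\\A&X&Xx\\0&0&1\end{pmatrix}.$$
Applying (2.2) to the right translate of $W$ by $p$ gives
$$\int W(M(A,h,x))V'(h)|\det h|^{s+\frac{a-1}2}dh=\gamma^*|\det A|^{1/2}\int R_xf_W(h)V'(h)|\det h|^sdh.\tag{3.2}$$

**Proof of Theorem A.** By (1.1) we may assume $r\ge1$. Write $M(A,h,0)=\mathrm{diag}(A,1,h)w$ with $w$ a permutation matrix. The group $wK_1(c)w^{-1}$ contains $\mathrm{diag}(U_{a+1}(\mathfrak o),K_r)$. So the value vanishes unless $\lambda$ is a partition, which we now assume, and it is a spherical function of $h$. Write
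$$W_\pi(M(A,\varpi^\nu,0))=\delta_n^{1/2}(\mathrm{diag}(A,1,\varpi^\nu))\,b_\nu .$$

In (3.2), take $x=0$ and $V'=W'_{z^\circ}$. Put $z=q^{-s}z^\circ$ and $Y_j=(qz_j)^{-1}$. We get
$$\sum_\nu b_\nu s_\nu(Y^{-1})=\Lambda(\alpha;z)\prod_{j=1}^r\gamma_\pi(z_j),\tag{3.3}$$
where $\Lambda$ is the integral on the right of (3.2), multiplied by a constant depending only on $A$.

The homogeneous component of $\Lambda$ of degree $b$ in $z$ comes from the part of $f_{W_\pi}$ on which $v(\det)=b+|\lambda|$. That part is compactly supported modulo $U_N$, and its coefficients are the $s_\kappa(\alpha)$. So this component is a Laurent polynomial in $z$ whose coefficients are *universal polynomials in $\alpha$*. We can therefore compute $\Lambda$ using unramified representations.

Put $E(\alpha,Y)=\sum_\zeta(-1)^{|\zeta|}s_{\lambda/\zeta}(\alpha)s_{\zeta'}(Y)$. The skew Cauchy identity gives
$$\sum_\mu s_{[\lambda;\mu]}(\alpha;\tilde\alpha)s_\mu(Y)=E(\alpha,Y)\prod_jL_{\tilde\pi}(Y_j).\tag{3.4}$$

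Suppose first that $\pi=\pi_\alpha$ with $\alpha\in\mathbf T^n$. By Shintani's formula, $b_\nu$ vanishes unless $\nu=(-\mu_r,\dots,-\mu_1)$ for a partition $\mu$. In that case
$$b_\nu=s_{(\lambda,0,\nu)}(\alpha)=s_{[\lambda;\mu]}(\alpha;\alpha^{-1}).$$
The last equality is Koike's formula for rational characters of $\mathrm{GL}_n(\mathbf C)$ [Ko, §2]. Now (3.3), (3.4) and (2.1) give
$$\Lambda(\alpha;z)=E(\alpha,Y)\prod_{i,j}(1-\alpha_iz_j)^{-1}.$$
Each homogeneous component of this identity is polynomial in $\alpha$, and $\mathbf T^n$ is Zariski dense in $\mathbf C^n$. So the identity holds for all $\alpha$.

For general $\pi$, (3.3) and (2.1) now read
$$\sum_\nu b_\nu s_\nu(Y^{-1})=\varepsilon(1,\pi,\psi)^r(Y_1\cdots Y_r)^{-c}E(\alpha,Y)\prod_jL_{\tilde\pi}(Y_j).$$
The left side converges for small $Y$. For $\nu=(c-\mu_r,\dots,c-\mu_1)$ we have $s_\nu(Y^{-1})=(Y_1\cdots Y_r)^{-c}s_\mu(Y)$. Comparing coefficients with (3.4) proves the theorem. ∎

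## 4. The spectral components of $R_xf$

**Lemma 4.1.** *Let $f$ be spherical on $G_N$ with compact support modulo $U_N$, and let $\rho$ be a tempered representation of $G_r$. Let $f^\rho$ be the spherical function on $G_N$ with symbol $\mathsf S(f)\prod_{i=1}^N\Gamma_\rho(z_i)$, expanded on $\mathbf T^N$. Let $\varphi(x)$ be the $\rho$-component of $|\det|^{1/2}R_xf$. Then*
$$\varphi(x)(h)=|\det h|^{(a+1)/2}f^\rho(\mathrm{diag}(A,h))\qquad\text{whenever }hx=\mathbf e_1 .$$

*Proof for $a=0$.* For a row vector $\eta\ne0$, let $\theta(\eta)\in\mathcal W(\rho,\psi)$ be the unique element that agrees with $|\det|^{-1/2}f$ on $\{h:{}^t\mathbf e_rh=\eta\}$. The function $\theta$ has compact support in $F^r\smallsetminus\{0\}$, and $\theta(\eta k)=\rho(k^{-1})\theta(\eta)$ for $k\in K_r$. Hence $\theta\in C_c^\infty(F^r)\otimes\mathcal W(\rho,\psi)$.

By (2.5) and the invariance of (2.4),
$$\langle\varphi(x),V\rangle=\int\psi(\eta x)\langle\theta(\eta),V\rangle\,d\eta .$$
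So $\varphi=\hat\theta$.

The function $f_1(h)=|\det h|^{-1/2}\varphi(h^{-1}\mathbf e_1)(h)$ is spherical. Apply (2.3) for $\rho\times\pi_z$ to the tensor $\theta$. This gives
$$\int f_1W_z'|\det|^{s-\frac12}dh=\gamma(s,\rho\times\pi_z,\psi)\int fW'_z|\det|^{s-\frac12}dh,$$
with the left side convergent for $\mathrm{Re}\,s\ll0$. By (2.8), $\mathsf S(f_1)$ is the expansion of $\mathsf S(f)\prod\Gamma_\rho(z_i)$ at $\infty$. Hence $f_1=f^\rho$.

*Proof for $a\ge1$.* Write $A=\mathrm{diag}(A',t)$ and fix $V\in\mathcal W(\rho,\psi)$. Separating the last row $\eta$ of $X$, we have $\langle\varphi(x),V\rangle=\int\mathcal I_f(\eta)\psi(\eta x)\,d\eta$, where
$$\mathcal I_f(\eta)=\iint f\begin{pmatrix}h&0&0\\X'&A'&0\\\eta&0&t\end{pmatrix}\overline V(h)|\det h|^{\frac{1-a}2}dX'\,dh .$$
The function $\mathcal I_f$ lies in $C_c^\infty(F^r)$.

First replace $f$ by $W_z$ with $z\in\mathbf T^N$. Then $\mathcal I_{W_z}(\eta)$ is the integral on the right of (2.2) for $\pi_z\times\tilde\rho$ at $s=\frac12$, applied to a right translate of $W_z$. Let $X_\eta$ be the $a\times r$ matrix with last row $\eta$ and other rows zero. The Whittaker function on the left of (2.2) is then
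$$W_z\begin{pmatrix}X_\eta&A\\h&0\end{pmatrix}=W_z\begin{pmatrix}A&X_\eta\\0&h\end{pmatrix}=\psi(\eta h^{-1}\mathbf e_1)\,W_z(\mathrm{diag}(A,h)).$$
Moreover $\gamma(\frac12,\pi_z\times\tilde\rho,\psi)^{-1}=\omega_\rho(-1)^N\prod_i\Gamma_\rho(z_i^{-1})$. Therefore
$$\mathcal I_{W_z}(\eta)=\omega_\rho(-1)\prod_i\Gamma_\rho(z_i^{-1})\int\psi(\eta h^{-1}\mathbf e_1)W_z(\mathrm{diag}(A,h))\overline V(h)|\det h|^{\frac{a-1}2}dh.\tag{4.1}$$

We check that both sides of (4.1) converge absolutely, uniformly in $z$.

* On the support of $W_z$, dominance bounds the norm of the exterior product of the last $a$ rows by the $a$-th power of the norm of the last row. So for fixed $\eta$, the variable $X'$ is bounded.
* On the left, for $h\in U_r\varpi^\nu K_r$, the $\nu_i$ are then bounded below. By the estimates in §2, the contribution of $\nu$ is $O\big((1+\|\nu\|)^Cq^{-\sum\nu_i/2}\big)$.
* On the right, the $\nu_i$ are bounded above, and the contribution of $\nu$ is $O\big((1+\|\nu\|)^Cq^{\sum\nu_i/2}\big)$.

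We may thus integrate (4.1) against $(\mathsf S(f)/\Delta)(z^{-1})\,d_{\mathrm{ST}}z$ and use (2.8). The substitution $h\mapsto-h$ removes the factor $\omega_\rho(-1)$. With $\Theta(h)=|\det h|^{(a+1)/2}f^\rho(\mathrm{diag}(A,h))$, formula (2.6) gives
$$\mathcal I_f(\eta)=\int\psi(-\eta x)\mathcal B(x)\,dx,\qquad\mathcal B(x)=Z_r\int(\Theta\overline V)(\mathrm{diag}(1,g)h^x)\,dg .$$

The function $\mathcal B$ is integrable and invariant under an open subgroup of $K_r$. Hence it is locally constant away from $0$. Fourier inversion gives $\langle\varphi(x),V\rangle=\mathcal B(x)$ for $x\ne0$.

By Lemma 2.1(b), $\varphi(x)-\Theta$ is therefore orthogonal on $\{h:hx=\mathbf e_1\}$ to every $V$. The restrictions of the $V$ to this set include all smooth equivariant functions with compact support modulo $U_r$. So $\varphi(x)=\Theta$ there. ∎

## 5. The recursion

Let $\mathcal C(\pi)$ be the space of $P_n(\mathfrak o)$-invariant $W\in\mathcal W(\pi,\psi)$ with $\mathsf S(W)\in(L_\pi(z)\mathbf C[z])^{\otimes N}$. For $n=1$ the symbol is the number $W(1)$. By (3.1), $W_\pi\in\mathcal C(\pi)$.

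**Proposition 5.1.** *Let $W\in\mathcal C(\pi)$, let $\sigma$ be admissible for $\pi$, and let $m\ge0$. Let $d\in K_r\,\mathrm{diag}(1,\dots,1,\varpi^{-m})$ have last column $x$. Put $(\kappa_1,\dots,\kappa_{a+1})=(\lambda,m)$ and $e_i=\kappa_i+N-i$.*

*If $(\lambda,m)$ is not dominant, then $W(M(A,h,x))=0$ for all $h\in G_r$. Otherwise, for each $\tau\in X_r(m,\sigma)$ there is $V_\tau\in\mathcal C(\tau)$ with*
$$\mathsf S(V_\tau)=\big(\ell_{\tau,e_1}\otimes\dots\otimes\ell_{\tau,e_{a+1}}\otimes H_{\tau,m}^{\otimes(r-1)}\big)\mathsf S(W),\tag{5.1}$$
*and for all $h\in G_r$,*
$$W(M(A,h,x))=\frac{\delta_n^{1/2}(\mathrm{diag}(A,1_{r+1}))}{|\det h|^{(a+1)/2}\,q^{m(r+1)/2}}\int_{X_r(m,\sigma)}\omega_\tau(-1)^{n-1}\gamma(1,\pi\times\tilde\tau,\psi)\,V_\tau(hd)\,d\tau.\tag{5.2}$$

*Proof.* **Step 0: reductions.** Twist $\pi$, $W$ and $\tau$ by $|\det|^b$, and put $w=q^{-b}$. Then $\mathsf S(W)(z)$ becomes $w^{-N(N-1)/2}\mathsf S(W)(wz)$, and $\gamma_\tau(z)$ becomes $\gamma_\tau(wz)$. So the function prescribed by (5.1) becomes $w^{|\lambda|+m}|\det|^bV_\tau$, where $|\lambda|=\sum\lambda_i$. Both sides of (5.2) are multiplied by $|\det A\det h|^b$. We may therefore assume $\sigma=\frac12$. Then $\tau=\rho\otimes|\det|^{1/2}$ with $\rho$ tempered, and $\gamma_\tau=\Gamma_\rho$.

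The value $W(M(A,h,x))$ depends only on $x$ modulo $\mathfrak o^r$. Also $W(M(A,h,kx))=W(M(A,hk,x))$ for $k\in K_r$. So we may assume
$$d=\begin{pmatrix}0&\varpi^{-m}\\1_{r-1}&0\end{pmatrix},\qquad x=\varpi^{-m}\mathbf e_1 .$$
Put $J=\{k\in K_r:kx\equiv x\bmod\mathfrak o^r\}$. Then $J=dK_1(m)d^{-1}$.

**Step 1: decomposition by the determinant.** For $b\in\mathbf Z$, let $T_b$ be the restriction of $|\det h|^{a/2}W(M(A,h,x))$ to $v(\det h)=b$, extended by zero. A Whittaker function is supported within a bounded distance of the dominant cone. Hence $T_b\in C_c^\infty(U_r\backslash G_r,\psi)$, and $T_b=0$ for $b\gg0$.

Let $f_b$ be the part of $f_W$ on which $v(\det)=b+|\lambda|$. It has compact support modulo $U_N$ and vanishes for $b<-|\lambda|$. Let $\varphi_b$ be the $\rho$-component of $|\det|^{1/2}R_xf_b$.

Both $T_b$ and $R_xf_b$ are right $J$-invariant; for the latter, note that matrices in the support of $f_b$ have integral last row. So $(T_b)_\rho$ and $\varphi_b$ lie in the finite-dimensional space $\mathcal W(\rho,\psi)^J$. This space is zero unless $c(\rho)\le m$.

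Now put $w=q^{1/2-s}$ and $\Phi(w)=\sum_bw^b\varphi_b$. Taking $V'=\overline V$ in (3.2), for all $V\in\mathcal W(\rho,\psi)$, gives an identity of rational functions:
$$\sum_bw^b(T_b)_\rho=\omega_\rho(-1)^{n-1}\gamma(s,\pi\times\tilde\rho,\psi)\,|\det A|^{1/2}\,\Phi(w).\tag{5.3}$$

**Step 2: the left side at $w=1$.** Evaluated at $h$, the left side of (5.3) equals $L(1-s,\tilde\pi\times\rho)P_\rho(w)$ for a Laurent polynomial $P_\rho$.

The exponents occurring in $P_\rho$ are bounded independently of $\rho$. They are bounded above because $T_b=0$ for $b\gg0$. They are bounded below because, by (5.3), $P_\rho$ is a constant multiple of
$$\varepsilon(s,\pi\times\tilde\rho,\psi)\,L(s,\pi\times\tilde\rho)^{-1}\,\Phi(w)(h).$$

By admissibility, the poles of $L(1-s,\tilde\pi\times\rho)$ lie on finitely many circles inside $|w|<1$, independent of $\rho$. This has two consequences. First, the expansion of this $L$-factor in $w^{-1}$ converges absolutely at $w=1$, uniformly in $\rho$. Second, the coefficients of $P_\rho$ are bounded linear combinations of a fixed finite set of the integrable functions $\rho\mapsto(T_b)_\rho(h)$.

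Thus $\sum_b\int|(T_b)_\rho(h)|\,d\rho<\infty$. Summing (2.7) over $b$ gives
$$|\det h|^{a/2}W(M(A,h,x))=\int\sum_b(T_b)_\rho(h)\,d\rho.\tag{5.4}$$

**Step 3: the right side at $w=1$.** For small $w$ we have, uniformly on $\mathbf T^N$,
$$\sum_bw^b\,\mathsf S(f_b)(z)=w^{-|\lambda|-N(N-1)/2}\,\mathsf S(W)(wz),$$
and the right side is holomorphic on the closed unit polydisc. By the residue theorem, the coefficient of $\sum_bw^bf_b^\rho$ at a dominant $\beta\in\mathbf Z^N$ is
$$w^{-|\lambda|-N(N-1)/2}\Big(\bigotimes_i\ell_{\tau,\beta_i+N-i}\Big)\big(\mathsf S(W)(w\,\cdot)\big).$$
This is rational in $w$. It is regular at $w=1$ because $L_\pi$ and $\gamma_\tau$ have no common pole.

Evaluations at the points $h$ with $hx=\mathbf e_1$ span the dual of $\mathcal W(\rho,\psi)^J$. So Lemma 4.1 shows that $\Phi$ is regular at $w=1$. It also shows that
$$\Phi(1)(h)=|\det h|^{(a+1)/2}f^*(\mathrm{diag}(A,h))\qquad(hx=\mathbf e_1),\tag{5.5}$$
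where $f^*$ is the spherical function whose coefficient at a dominant $\beta$ is
$$c^*_\beta=\Big(\bigotimes_i\ell_{\tau,\beta_i+N-i}\Big)\mathsf S(W).$$

The matrices with $hx=\mathbf e_1$ form the set $U_r\,\mathrm{diag}(\varpi^m,G_{r-1})$. If $(\lambda,m)$ is not dominant, then (5.5) gives $\Phi(1)=0$. The asserted vanishing then follows from (5.3) and (5.4). Assume from now on that $(\lambda,m)$ is dominant.

**Step 4: identification of $\Phi(1)$.** Put
$$C=\delta_a^{1/2}(A)|\det A|^{r/2}q^{-mr/2},\qquad V(g)=C^{-1}\Phi(1)(gd^{-1}).$$
Then $V$ is $K_1(m)$-invariant. We have $\begin{pmatrix}0&1\\g&0\end{pmatrix}=\mathrm{diag}(\varpi^m,g)\,d$, and
$$|\varpi^m\det\varpi^\nu|^{(a+1)/2}\,\delta_N^{1/2}(\varpi^{(\lambda,m,\nu)})=C\,\delta_{r-1}^{1/2}(\varpi^\nu).$$
By (5.5), the coefficient of $V_-$ at a dominant $\nu$ is therefore $c^*_{(\lambda,m,\nu)}$ if $\nu_1\le m$, and $0$ otherwise.

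Since $\mathsf S(W)$ is antisymmetric, this says that
$$\mathsf S(V_-)=\sum_{p_1,\dots,p_{r-1}<m+r-1}\Big[\big(\ell_{\tau,e_1}\otimes\dots\otimes\ell_{\tau,e_{a+1}}\otimes\ell_{\tau,p_1}\otimes\dots\otimes\ell_{\tau,p_{r-1}}\big)\mathsf S(W)\Big]\prod_iz_i^{p_i}.$$
We may also allow $p_i=m+r-1$. Indeed $m+r-1=e_{a+1}$, so these terms vanish by antisymmetry.

By Lemma 2.2, $\mathsf S(V_-)$ is then the expansion at $\infty$ of $\prod_i\Gamma_\rho(z_i)$ times the right side of (5.1). By Lemma 2.1(a), $\mathsf S(V_+)$ equals the right side of (5.1).

Put $V_\tau=|\det|^{1/2}V\in\mathcal W(\tau,\psi)$. Then $f_{V_\tau}=V_+$, so (5.1) holds. Since $H_{\tau,m}$ takes values in $L_\tau\mathbf C[z]$, we have $V_\tau\in\mathcal C(\tau)$. Finally,
$$\Phi(1)(h)=C\,q^{-m/2}|\det h|^{-1/2}V_\tau(hd),\qquad\gamma(\tfrac12,\pi\times\tilde\rho,\psi)=\gamma(1,\pi\times\tilde\tau,\psi).$$
Substituting these in (5.3) at $w=1$, and then in (5.4), gives (5.2). ∎

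## 6. Proof of Theorem B

**Part 1.** We reduce $g\in G_n$ using $U_n$ on the left and, at first, only $P_n(\mathfrak o)$ on the right.

In the submatrix formed by the first $n-1$ columns, exactly one row is a linear combination of the rows below it. Call it row $i_0$, and clear it. By the Iwasawa decomposition of $G_{n-1}$, we can then make the first $n-1$ columns equal to $t_i\mathbf e_i$ for $i\ne i_0$. Use row $i_0$ to clear the entries above it in the last column.

For $i>i_0$, write the $i$-th entry of the last column as $t_ix_i$. Row and column operations allow us to add to $x_i$ any element of $\mathfrak o+\sum_{l>i}\mathfrak o x_l$. If $i_0<n$, arrange that $|x_n|\ge1$. Then make $x_i=0$ whenever $i<n$ and $|x_i|\le\max_{l>i}|x_l|$. After absorbing units into $t$, we reach $t\xi(I,\mathbf m)$ with $m_1>\dots>m_k\ge0$.

Suppose that $k\ge1$ and $m_1\ge c$. In $\xi(I,\mathbf m)$, subtract $\varpi^{m_1}$ times the last column from the column $\mathbf e_{i_1}$. This is right multiplication by an element of $K_1(c)$. Integral operations on the first $n-1$ columns turn the new column into $\varpi^{m_1}\mathbf e_{i_0}$. Row $i_1$ can now be used to clear the last entry of row $i_0$.

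After reordering columns, we have a representative attached to $I\smallsetminus\{i_0\}$ and $(m_2,\dots,m_k)$. Repeat until $k=0$ or $m_1<c$.

**Part 2.** We prove the statement for every $n$, every $\pi$ and every $W\in\mathcal C(\pi)$, with $D$ replaced by $(\mathcal L_1\otimes\dots\otimes\mathcal L_{n-1})\mathsf S(W)$. For $W=W_\pi$ this is the stated determinant, by (3.1).

We use induction on $k$. For $k=0$ we have $\xi=1$, and the statement is the definition of the symbol.

Let $k\ge1$. Put $a=i_0-1$, $r=r_1$, $p=i_1-i_0$ and $t'=\mathrm{diag}(t_{i_0+1},\dots,t_n)$. Then $t\xi(I,\mathbf m)=y_0M(A,h,x)$, where
$$A=y_0^{-1}\mathrm{diag}(t_1,\dots,t_a),\qquad h=y_0^{-1}t',\qquad x=\sum_{j\ge1}\varpi^{-m_j}\mathbf e_{i_j-i_0}.$$
By $P_n(\mathfrak o)$-invariance we may replace $A$ by $\varpi^{(\kappa_1,\dots,\kappa_a)}$.

Let $d$ be the matrix with columns $\mathbf e_l$ for $l\ne p$, followed by $x$. It lies in $K_r\,\mathrm{diag}(1,\dots,1,\varpi^{-m_1})$, and
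$$hd=y_0^{-1}\,t''\,\xi\big(\{i_j-i_0\}_{j\ge1},(m_2,\dots,m_k)\big),$$
where $t''$ is $t'$ with $t_{i_1}$ replaced by $y_1$.

Apply Proposition 5.1. Then apply the induction hypothesis to $V_{\tau_1}\in\mathcal C(\tau_1)$, using that $\sigma+\frac12$ is admissible for $\tau_1$. The two sets of support conditions combine into the stated ones. By (5.1), the functionals compose to the $\mathcal L_i$. The new central character factors are $\omega_\pi(y_0)\,\omega_{\tau_1}((-1)^{n-1}y_1/y_0)$.

Finally, $\delta_r^{1/2}(t'')=\delta_r^{1/2}(t')\,q^{m_1(r+1-2p)/2}$. So the modulus factors multiply to
$$\frac{\delta_n^{1/2}(t)}{\delta_r^{1/2}(t')}\;q^{-m_1(r+1)/2}\;\delta_r^{1/2}(t'')=\delta_n^{1/2}(t)\,q^{-m_1(i_1-i_0)}.$$
This completes the induction. ∎

## 7. Proof of Corollary C

**Part 1.** For unitary $\pi$ we have $|\varepsilon(1,\pi,\psi)|=q^{-c/2}$. So Theorem A gives
$$|W_\pi(M(A,h,0))|=q^{car/2}\,\delta_n^{1/2}\big(\varpi^{(\lambda,0,-\mu_r,\dots,-\mu_1)}\big)\,|s_{[\lambda;\mu]}(\alpha;\tilde\alpha)|.$$
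Taking $\lambda=\mu=0$ and $a=\lfloor(n-1)/2\rfloor$ gives the lower bound.

If $c=1$, every double coset in $U_n\backslash G_n/K_1(1)$ contains a monomial matrix. The $\delta_n^{1/2}$ factor above is at most $2^{-(\lambda_1+\mu_1)/2}$. If $\pi$ is tempered, then $|\alpha_i|,|\tilde\alpha_i|\le1$, so the last factor is $\ll_n(1+\lambda_1+\mu_1)^{O_n(1)}$. This gives the upper bound.

**Part 2.** Use the standard additive character of $\mathbf A/\mathbf Q$. Scale $\phi$ so that its Whittaker coefficient is $W_\infty\prod_pW_{\Pi_p}$. This coefficient is an average of $\phi$ against a unitary character over a probability space. By Part 1,
$$\|\phi\|_\infty\ge\mathcal N^{\vartheta_n}\sup|W_\infty|.$$

The Rankin–Selberg formula for the Petersson norm ([JS]; see [LM, §4]) gives
$$\|\phi\|_2^2=C_n\,\langle W_\infty,W_\infty\rangle\,\operatorname*{Res}_{s=1}L^S(s,\Pi\times\tilde\Pi)\prod_{p\mid\mathcal N}\langle W_{\Pi_p},W_{\Pi_p}\rangle .$$
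Here $S$ consists of $\infty$ and the primes dividing $\mathcal N$, and the local norms are the mirabolic integrals (2.4). For $p\mid\mathcal N$, (1.1) and Cauchy's identity give
$$\langle W_{\Pi_p},W_{\Pi_p}\rangle=(1-p^{-n})^{-1}\prod_{i,j}(1-\alpha_i\overline{\alpha_j}/p)^{-1}.$$

The exponents of $\Pi_p$ are at most $\frac12-\frac1{n^2+1}$ in absolute value, also at ramified primes [MS]. Hence this local norm and $L(1,\Pi_p\times\tilde\Pi_p)^{-1}$ are both $O_n(1)$.

The conductor of $\Pi\times\tilde\Pi$ is at most $\mathcal N^{2n}$ [BH]. By Li's bound at the edge of the critical strip [Li], the residue at $s=1$ of the finite part of $L(s,\Pi\times\tilde\Pi)$ is therefore $\ll_{\epsilon,\Pi_\infty}\mathcal N^\epsilon$. It follows that $\|\phi\|_2\ll\mathcal N^\epsilon$, which proves the claim. ∎

## References

[As] E. Assing, *On the size of p-adic Whittaker functions*, arXiv:1710.00360.

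[Be] J. Bernstein, *P-invariant distributions on GL(N) and the classification of unitary representations of GL(N) (non-archimedean case)*, Lecture Notes in Math. 1041 (1984).

[BH] C. Bushnell, G. Henniart, *An upper bound on conductors for pairs*, J. Number Theory 65 (1997).

[BKL] A. Booker, M. Krishnamurthy, M. Lee, *Test vectors for Rankin–Selberg L-functions*, J. Number Theory 209 (2020).

[BP] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, Invent. Math. 225 (2021).

[BT] F. Brumley, N. Templier, *Large values of cusp forms on $\mathrm{GL}_n$*, Selecta Math. 26 (2020).

[BZ] I. Bernstein, A. Zelevinsky, *Representations of the group GL(n,F), where F is a local non-archimedean field*, Uspekhi Mat. Nauk 31 (1976).

[De] P. Delorme, *Formule de Plancherel pour les fonctions de Whittaker sur un groupe réductif p-adique*, Ann. Inst. Fourier 63 (2013).

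[FP] M. Abouzaid et al., *First Proof*, arXiv:2602.05192.

[GK] J. Girsch, R. Kurinczuk, *Newforms in cuspidal representations*, arXiv:2502.00116.

[Gr] A. Groutides, *Local newforms, Paškūnas–Stevens Whittaker functions, and explicit test vectors for GL(n)×GL(n)*, arXiv:2610.08633.

[JPSS1] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Conducteur des représentations du groupe linéaire*, Math. Ann. 256 (1981).

[JPSS2] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. 105 (1983).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[Ka] M. Karameris, *Parahoric spherical Whittaker functions*, arXiv:2610.40021.

[Ko] K. Koike, *On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters*, Adv. Math. 74 (1989).

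[Li] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010).

[LM] E. Lapid, Z. Mao, *A conjecture on Whittaker–Fourier coefficients of cusp forms*, J. Number Theory 146 (2015).

[Ma] N. Matringe, *Essential Whittaker functions for GL(n)*, Doc. Math. 18 (2013).

[Mi] M. Miyauchi, *Whittaker functions associated to newforms for GL(n) over p-adic fields*, arXiv:1201.3507.

[MS] W. Müller, B. Speh, *Absolute convergence of the spectral side of the Arthur trace formula for $\mathrm{GL}_n$*, Geom. Funct. Anal. 14 (2004).

[Sa] A. Saha, *Large values of newforms on GL(2) with highly ramified central character*, arXiv:1412.5570.

[Sh] T. Shintani, *On an explicit formula for class-1 "Whittaker functions" on $\mathrm{GL}_n$ over $\mathfrak P$-adic fields*, Proc. Japan Acad. 52 (1976).

[Te] N. Templier, *Large values of modular forms*, Camb. J. Math. 2 (2014).
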